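\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tc}{\widetilde{c}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\spr}{\mathrm{spr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Mref}{M_{\mathrm{ref}}}

\title{Weighted Matching in General Graphs in $\tO(n^{7/3})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds a maximum weight matching, or a minimum cost perfect matching, in an $n$-vertex general graph with integer weights of magnitude at most $W$ in $\tO(n^{7/3}\log^2 W)$ time. For polynomially bounded weights, this is the first polynomial improvement on dense graphs over the $\tO(n^{5/2})$ bound of Gabow and Tarjan (1991). The recent algorithms for maximum cardinality matching yield weighted algorithms only at a cost linear in $W$.

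We carry the weighted relabeling idea of Bernstein, Blikstad, Saranurak and Tu (FOCS 2024) from push-relabel to Edmonds' blossom algorithm. Each edge has a weight that says how far the labels of its endpoints may drift before the edge must be read, and expanders are used to watch this drift. The algorithm is combinatorial and uses neither fast matrix multiplication nor a flow solver.
\end{abstract}

\tableofcontents

\section{Introduction}

Weighted matching in general graphs is one of the founding problems of combinatorial optimization. It underlies Christofides' heuristic, the Chinese postman problem, and shortest paths in undirected graphs with negative lengths. We begin by reviewing how its running time has developed. The input has $n$ vertices, $m$ edges, and integer weights of absolute value at most $W\ge2$. The notation $\tO(\cdot)$ suppresses factors polylogarithmic in $n$.

\paragraph{Primal-Dual and Scaling Algorithms.}
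Edmonds \cite{Edm65} solved the problem by $n/2$ searches, each of which adjusts dual labels until an augmenting path of tight edges appears. Better implementations of a search \cite{GMG86,Gab18} brought the total to $O(mn+n^2\log n)$. Gabow \cite{Gab85} introduced scaling, and Gabow and Tarjan \cite{GT91} reached $\tO(m\sqrt n\log W)$. Duan, Pettie and Su \cite{DPS18} sharpened this to $O(m\sqrt n\log(nW))$. On dense graphs, the exponent has stayed at $5/2$ for thirty-five years.

\paragraph{Small Weights.}
Algebraic methods take $\tO(Wn^{\omega})$ time \cite{CGS15}, and maximum weight matching reduces to $W$ computations of a maximum cardinality matching \cite{HK12,Pet12}. These bounds help only when $W$ is small.

\paragraph{Bipartite and Unweighted Graphs.}
The $m\sqrt n$ barrier has fallen in both of the main special cases. Weighted bipartite matching is solved in almost-linear time through minimum cost flow \cite{BLN20,CKL22}. On dense graphs there are also combinatorial $n^{2+o(1)}$-time algorithms for maximum flow \cite{BBST24} and minimum cost flow \cite{HJS26}. For cardinality matching in general graphs, recent preprints give $n^{2+o(1)}$ \cite{LLZ26} and $m^{1+o(1)}$ \cite{OAI26} time.

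Can the exponent $5/2$ be beaten when weights and odd cycles are both present? We show that it can.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an $n$-vertex graph with integer edge weights of absolute value at most $W$, with high probability finds a maximum weight matching in $\tO(n^{7/3}\log^2W)$ time. The same holds for minimum cost perfect matching.
\end{theorem}

For $W=\mathrm{poly}(n)$, this is polynomially faster than \cite{GT91,DPS18} once $m\ge n^{11/6+\varepsilon}$. On dense graphs it is also faster than the bounds that are linear in $W$ once $W\ge n^{1/3+\varepsilon}$, even with a linear-time cardinality algorithm or with $\omega=2$.

\paragraph{Our Algorithm at a Glance.}
The starting point is the central idea of \cite{BBST24}. A labeling algorithm need not look at an edge every time a label changes. One can give the edge a \emph{weight} and look at it only after the labels have moved by that much. There, the weights come from a directed expander hierarchy, and one proves that a good flow exists whose paths have small total weight.

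We apply this to the dual labels of Edmonds' search. The weight of an edge is its slack at the last checkpoint. Edges of equal weight are grouped into expanders, and a search reads only the edges at vertices that have drifted away from the rest of their expander. To keep the weights useful, we lower the costs of a random sample of edges. The augmenting paths then contain edges that are not truly tight, and we prove that their total slack is small. This bound plays the role of the path-weight bound of \cite{BBST24}.

Several other ingredients have earlier sources. We measure progress by the sum of the logarithms of the slacks, as interior point methods and the balancing weights of Li \cite{Li26} do. Using expanders to detect changes of slack goes back to \cite{BLN20}. Our sampling lemma is in the style of Clarkson \cite{Cla95}, and Assadi \cite{Ass24} used such a lemma for matching duals. The coarse phase follows \cite{GT91,DP14}. Liquidating large blossoms, re-solving small ones, and postponing a few free vertices to the end are from \cite{DPS18}. What is new is the combination of the weighted search with discounted costs, together with a treatment of blossoms that makes the two compatible.

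\paragraph{Future Work.}
We do not reach $n^{2+o(1)}$ time, and we do not improve the known bounds for sparse graphs. The obstacle to the former is that a blossom hides the drift of the edges inside it, so we only let blossoms of at most $n^{2/3}$ vertices grow. A deterministic algorithm is also open.

\paragraph{Organization.}
Section~\ref{sec:overview} is an overview and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:search} develops the weighted search. Section~\ref{sec:solve} proves Theorem~\ref{thm:main}, assuming a procedure that Section~\ref{sec:rounds} constructs. Appendix~\ref{app} contains two deferred proofs.

\section{Technical Overview}\label{sec:overview}

As in other scaling algorithms, it suffices to halve a duality gap $\Gamma$. After about $n^{1/3}$ standard phases, each taking $O(n^2)$ time, only about $n^{2/3}$ augmentations remain. Our goal is to perform each of them in $\tO(n^{5/3})$ time. We ignore logarithmic factors in this section, and at first we also ignore blossoms.

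\subsection{Edge Weights in Edmonds' Search}

Fix reference labels $\pi^0$, and let $f=\pi-\pi^0$ be the drift of the current labels. An edge $uv$ whose reference slack is about $w$ cannot become tight before $f(u)+f(v)$ reaches $w$. Watching the two endpoints separately is of no use, because labels travel far and neighbors often travel in opposite directions.

We therefore group the edges of each weight into bipartite expanders. If the left side of an expander has drifted by about $\theta$ and the right side by about $-\theta$, none of its edges has to be read. We read only the edges at vertices that depart from this pattern, and call their number the \emph{spread}. During one search, $f(u)+f(v)$ first falls and then rises. The cost of a search is thus governed by the spread at its two ends.

\subsection{Keeping the Weights Good}

We work in \emph{rounds}. When the spread exceeds $n^{5/3}$, the round ends and we recompute the weights in $O(n^2)$ time. We can afford $n^{1/3}$ rounds.

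By expansion, a large spread means that many slacks have changed by a constant factor. Suppose that no slack could shrink by more than a factor $1-\delta$ in a round, where $\delta=n^{-1/3}$. Then those changes would be increases, and the sum of the logarithms of the slacks would rise by $n^{5/3}$. This can happen only $n^{1/3}$ times.

We enforce the restriction on a random sample of edges, by discounting the cost of each by a $1-\delta$ fraction of its slack. Almost all other edges then obey it as well. The price is that a discounted edge may enter the matching while its true slack is positive. If the labels move by at most $T$ in a round, the true slack acquired is $O(T/\delta)$ per augmenting path. With $x$ paths left we take $T\approx\delta\Gamma/x$. The acquired slack then adds up to a harmonic sum, and about $1/\delta$ rounds run to their time limit.

\subsection{Handling Blossoms}

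Blossoms cause two difficulties. First, an edge inside a growing blossom has large drift while its slack does not change. We let a blossom grow only if it has at most $n^{2/3}$ vertices, so that there are only $n^{5/3}$ such edges. When a larger blossom forms, we \emph{park} a free vertex in it. At most $n^{1/3}$ vertices are parked at a time, and the few that remain free are matched at the very end by ordinary searches.

Second, a blossom built from discounted edges hides true slack, which a later path could pick up without paying for it. We therefore rebuild all blossoms at the start of each round. They are small, so the algorithm of \cite{GT91} does this in $n\cdot(n^{2/3})^{3/2}=n^2$ time.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notation.}
We assume that $n$ exceeds a suitable constant. Arithmetic on $O(\log(nW))$-bit numbers takes unit time. We assume $\log W\le n^{1/3}$, since otherwise the $O(n^3)$ algorithm proves Theorem~\ref{thm:main}. We write $\pi(S)=\sum_{v\in S}\pi(v)$, and likewise for functions on edges. Throughout,
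\[
\tau=\lceil n^{2/3}\rceil,\qquad R=n/\tau,\qquad \delta=1/R,\qquad \Lambda=\lceil\log^2 n\rceil .
\]
A vertex set is \emph{small} if it has at most $\tau$ vertices, and \emph{large} otherwise.

\paragraph{The Instance.}
Both problems reduce to minimum cost perfect matching in a complete graph with $n$ even and nonnegative integer costs. For maximum weight matching, add a vertex if needed, give missing and negative edges weight $0$, and subtract all weights from $W$. For perfect matching, add $W$ to all costs and give missing edges cost $2nW$. We let $W$ bound the resulting costs and multiply them by $n^7$ to obtain $c$. A perfect matching whose cost exceeds the optimum by less than $n^7$ is then optimal.

\paragraph{Duals.}
A \emph{dual} consists of labels $\pi\in\mathbb R^V$ and values $z\ge0$ supported on a laminar family of odd sets of size at least $3$. The \emph{slack} of an edge and the \emph{objective} are
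\[
s(uv)=c(uv)-\pi(u)-\pi(v)+2\sum_{B\ni u,v}z(B),\qquad D=\pi(V)-\sum_Bz(B)(|B|-1).
\]
The dual is \emph{feasible} if $s\ge0$, and an edge is \emph{tight} if its slack is $0$. For a matching $M$, let $F(M)$ be its set of free vertices and $M[B]$ its set of edges inside $B$. We say that $M$ \emph{fills} $B$ if $|M[B]|=(|B|-1)/2$. The \emph{defect} of $M$ is
\begin{equation}\label{eq:def}
\df(M):=c(M)+\pi(F(M))-D=s(M)+\sum_Bz(B)\bigl(|B|-1-2|M[B]|\bigr).
\end{equation}
It is nonnegative if the dual is feasible. We use the same terms for other cost functions.

To \emph{liquidate} $B$ is to subtract $z(B)$ from the labels in $B$ and then set $z(B)=0$. The following is immediate from the definitions.

\begin{fact}\label{fact:liq}
Liquidating $B$ adds $z(B)$ to the slack of each edge leaving $B$ and changes no other slack. It raises the defect of any matching by at most $z(B)$.
\end{fact}

\paragraph{Blossoms and Searches.}
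We use the standard notion of a blossom, which is an odd alternating cycle whose members are vertices or smaller blossoms \cite{GMG86,Gab18}. The blossoms in use form a forest, and the matching fills each of them. The maximal blossoms and the vertices outside all blossoms are called \emph{nodes}. A \emph{structured solution} consists of a matching, such a forest, and a feasible dual supported on the forest, such that all matched edges and all edges of blossom cycles are tight. Its matching has defect $0$.

A \emph{search} takes some free nodes as roots and grows alternating trees of tight edges. Nodes at even depth are \emph{outer}, nodes at odd depth are \emph{inner}, and their vertices inherit these names. As a clock advances, $\pi$ rises at unit rate on outer vertices and falls at unit rate on inner ones. The value $z$ changes in the same way on outer and inner blossoms. An inner blossom is expanded when its value reaches $0$. When an edge from an outer node becomes tight, the search acts according to the other end:
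\begin{itemize}[nosep]
\item If it is an unreached matched node, the tree grows.
\item If it is an outer node of the same tree, a new outer blossom is formed.
\item If it is an outer node of another tree, or a free node that is not a root, the search augments and ends.
\end{itemize}

\begin{fact}[\cite{Edm65,GMG86,Gab18}]\label{fact:search}
A search has the following properties.
\begin{enumerate}[(a),nosep]
\item The solution is structured at all times, and $D$ rises at a rate equal to the number of roots.
\item An outer vertex stays outer. It can be made free in place of its root by flipping an alternating path, and the solution remains structured.
\item If the costs are integers, $\pi$ and $z$ are half-integral, and the labels of the roots' free vertices differ by integers, then all events occur at half-integral times.
\item A search can be run in $O(n^2)$ time.
\end{enumerate}
\end{fact}

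We use two results of Gabow and Tarjan. The first is their algorithm for what they call an optimum structured matching.

\begin{theorem}[\cite{GT91}]\label{thm:GT}
\begin{enumerate}[(a),nosep]
\item In a complete graph with an even number $k$ of vertices and integer costs of magnitude at most $N$, a structured solution with a perfect matching can be found in $\tO(k^{5/2}\log N)$ time.
\item Given any graph and a matching, a maximal set of vertex-disjoint augmenting paths can be found in linear time.
\end{enumerate}
\end{theorem}

\paragraph{Expanders.}
The volume $\vol(S)$ is the sum of the degrees in $S$. A graph is a \emph{$\phi$-expander} if at least $\phi\min\{\vol(S),\vol(\overline S)\}$ edges leave every vertex set $S$.

\begin{theorem}[\cite{SW19}]\label{thm:SW}
For some $\phi=\Omega(1/\log^3n)$, the vertices of a graph with $O(n)$ vertices and $m$ edges can be partitioned in $\tO(m+n)$ time so that, with high probability, each part induces a $\phi$-expander and at most $m/2$ edges join different parts.
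\end{theorem}

\section{The Weighted Search}\label{sec:search}

In this section we are given costs $\tc$, reference labels $\pi^0$, a horizon $T$, and a partition of the edges into three classes:
\begin{itemize}[nosep]
\item a set $H$ of \emph{explicit} edges;
\item \emph{weighted} edges $e=uv$, each with a weight $0<w(e)\le\tc(e)-\pi^0(u)-\pi^0(v)$, where the weights take $O(\log n)$ distinct values;
\item \emph{idle} edges $uv$, which satisfy $\tc(uv)-\pi^0(u)-\pi^0(v)>2T$.
\end{itemize}
Given labels $\pi$, we write $f=\pi-\pi^0$. For a weighted edge we put $\mu(uv)=\min\{1,|f(u)+f(v)|/w(uv)\}$, and for the other edges $\mu=0$.

\begin{theorem}[Weighted Search]\label{thm:search}
After $\tO(n^2)$ preprocessing time, the following holds with high probability. Every label vector $\pi$ has a \emph{spread} $\spr(\pi)\in[0,n^2]$, computable in $\tO(n)$ time, such that:
\begin{enumerate}[(i)]
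\item $\sum_e\mu(e)\ge\frac\phi2\,\spr(\pi)$.
\item Consider a search for the costs $\tc$ during which $f\le T$. Suppose that the only large nodes at its start are free nodes that are not roots, and that it is stopped if it forms a large blossom. If it takes the labels from $\pi$ to $\pi'$, then it can be run in $\tO(|H|+n\tau+\spr(\pi)+\spr(\pi'))$ time. The term $\spr(\pi)$ can be dropped if $\pi\le\pi^0$.
\end{enumerate}
\end{theorem}

The search in (ii) is an exact search on the complete graph. Only its implementation is lazy.

\subsection{Pieces and Spread}

Make a left and a right copy of each vertex. View each weighted edge as joining the left copy of one endpoint to the right copy of the other. For each weight, apply Theorem~\ref{thm:SW} to the edges of that weight, remove the edges inside the parts, and repeat. This partitions the weighted edges into \emph{pieces}. A piece $X$ is a bipartite $\phi$-expander whose edges have a common weight $w_X$, and each vertex lies in $O(\log^2n)$ pieces.

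On a piece $X$, let $g=f$ on the left copies and $g=-f$ on the right copies. Choose $\theta_X$ so that each of $\{g>\theta_X\}$ and $\{g<\theta_X\}$ has at most half of the volume of $X$. Define
\[
C_X=\{v\in X:|g(v)-\theta_X|\ge w_X/2\},\qquad \spr(\pi)=\sum_X\vol_X(C_X).
\]
The pieces have $\tO(n)$ vertices in total, so sorting gives the spread in $\tO(n)$ time.

\begin{proof}[Proof of Theorem~\ref{thm:search}(i)]
Fix $X$, and let $\partial(t)$ be the number of its edges leaving $\{g>t\}$. For $\theta_X<t<\theta_X+w_X/2$, the set $\{g>t\}$ has at most half of the volume and contains $C_X\cap\{g>\theta_X\}$. For $\theta_X-w_X/2<t<\theta_X$, its complement has at most half of the volume and contains $C_X\cap\{g<\theta_X\}$. By expansion,
\[
\int_{\theta_X-w_X/2}^{\theta_X+w_X/2}\partial(t)\,dt\ \ge\ \phi\,\frac{w_X}2\,\vol_X(C_X).
\]
An edge $ab$ contributes at most $\min\{w_X,|g(a)-g(b)|\}=w_X\,\mu(ab)$ to the integral. Divide by $w_X$ and sum over the pieces.
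\end{proof}

\subsection{Implementation}

Call a left vertex $a$ and a right vertex $b$ of a piece $X$ a \emph{critical pair} if $f(a)+f(b)\ge w_X$. They need not be adjacent. Each vertex of each piece has a pointer into its list of edges in that piece, which is reset when a search starts. The vertex is \emph{open} until the pointer reaches the end of the list. We add one rule to the search:
\begin{quote}
While some critical pair consists of two open vertices, advance both pointers and \emph{reveal} the two edges passed. Do not advance the clock in the meantime.
\end{quote}
The search looks only at explicit and revealed edges.

\begin{proof}[Proof of Theorem~\ref{thm:search}(ii)]
\emph{Correctness.} An idle edge has positive slack, because $f\le T$. Suppose the ends of a weighted edge $ab$ do not form a critical pair. Then its slack is at least $\tc(ab)-\pi(a)-\pi(b)\ge w(ab)-f(a)-f(b)>0$. If they do form a critical pair, the rule ensures that one of them is not open, so the edge has been revealed. Hence the search misses no tight edge.

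\emph{Revealed edges.} Fix a pair $a,b$. While neither is outer, $f(a)+f(b)$ does not increase. Once one is outer it stays outer, and the sum does not decrease. A pair that is critical at some time is therefore critical at the start or at the end of the search. At that moment $g(a)-g(b)\ge w_X$, so $a$ or $b$ lies in $C_X$. Each application of the rule thus advances the pointer of a vertex that is in $C_X$ at the start or at the end. There are at most $\spr(\pi)+\spr(\pi')$ applications. If $\pi\le\pi^0$, no pair is critical at the start.

\emph{Data structures.} Only $O(n)$ nodes exist in the course of a search, and each changes its status $O(1)$ times. Every node that does so is small, except possibly a final large blossom. We can therefore store the node and status of each vertex explicitly, with $O(n\tau)$ updates in total. Labels are stored as linear functions of the clock.

The search events are found as usual. Each non-outer vertex $v$ keeps the known edge $uv$, with $u$ outer, that minimizes $\tc(uv)-\pi(u)$. The passage of time does not change this edge. Heaps hold the event times of unreached vertices, of known edges between outer vertices, and of inner blossoms. An edge inside a single node is discarded when it is extracted. Each edge is processed when it is revealed and when one of its ends becomes outer.

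For each piece, side and status, we keep the open vertices in a heap ordered by $f$. This order also does not change with time. The maximum of $f(a)+f(b)$ over the open pairs of a piece is then the maximum of nine linear functions of the clock, so its next critical time is found in $O(1)$ time. A global heap holds these times. Each vertex update or pointer advance costs $\tO(1)$, and the bound follows.
\end{proof}

\section{Solving Weighted Matching}\label{sec:solve}

Between calls to our subroutines we do not keep a structured solution. We keep only the following.

\begin{definition}
A \emph{state} is a matching $M$ and a dual $(\pi,z)$ such that $\pi$ and $2z$ are integral, all slacks are positive, and every set in $\supp z$ is small and filled by $M$.
\end{definition}

In a state, $\df(M)=s(M)$. The main step halves this quantity while leaving a few more vertices free.

\begin{theorem}[Halving]\label{thm:halve}
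Let $\Gamma\ge n^7$. Given a state $(M,\pi,z)$ with $\df(M)\le\Gamma$, we can compute, with high probability and in $\tO(n^{7/3}\log W)$ time, a state with defect at most $\Gamma/2$ and at most $|F(M)|+R\Lambda$ free vertices.
\end{theorem}

The next lemma recovers a structured solution from a dual. It is proved in Appendix~\ref{app}.

\begin{lemma}[Rebuilding]\label{lem:rebuild}
Let $c'$ be integer costs, and let $(\pi,z)$ be feasible for $c'$, with $\pi$ integral and all sets in $\supp z$ small. Suppose all these numbers have $O(\log(nW))$ bits. In $\tO(n^2\log W)$ time we can compute a structured solution $(M',\pi',z')$ for $c'$, with small blossoms and a half-integral dual, such that
\[
\pi'\le\pi,\qquad \pi'=\pi\text{ on }F(M'),\qquad D(\pi',z')\ge D(\pi,z).
\]
If the edges tight for $(\pi,z)$ form a matching $M$ that fills every set in $\supp z$, then we can take $M'=M$.
\end{lemma}

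\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with any perfect matching, $\pi\equiv-1$ and $z=0$. This is a state with defect at most $\Gamma=n^8W$. Apply Theorem~\ref{thm:halve} and halve $\Gamma$ until $\Gamma<n^7$. This takes $O(\log(nW))$ calls. It yields a state $(M,\pi,z)$ with $s(M)<n^7$ and $O(R\Lambda\log(nW))$ free vertices.

Let $c'=c-s$ on $M$ and $c'=c$ elsewhere. The edges tight for $c'$ are exactly those of $M$, so Lemma~\ref{lem:rebuild} gives a structured solution with matching $M$. Run ordinary searches until the matching is perfect, which takes $\tO(Rn^2\log W)$ time. The resulting matching $M'$ minimizes $c'$. For every perfect matching $M^*$,
\[
c(M')\le c'(M')+s(M)\le c'(M^*)+s(M)<c(M^*)+n^7 .
\]
Hence $M'$ is optimal for $c$.
\end{proof}

\subsection{Halving the Defect}

Let $\Mref$ be the input matching of Theorem~\ref{thm:halve}, and let $Z=F(\Mref)$. The \emph{excess} of a matching $M$ is $|F(M)|-|Z|$. We measure dual progress by $\df(\Mref)$, evaluated at the current dual. It starts at no more than $\Gamma$ and is never negative.

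Put $\gamma=\lceil\Gamma/n^5\rceil$. To \emph{round} a dual is to replace $\pi$ by $\lfloor\pi\rfloor-\gamma$. This adds at least $2\gamma$ to every slack and at most $n(\gamma+1)$ to every defect.

The first part of the procedure is standard, and we prove it in Appendix~\ref{app}. The second part is proved in Section~\ref{sec:rounds}.

\begin{lemma}[Coarse Phase]\label{lem:coarse}
In $\tO(n^{7/3}+n^2\log W)$ time we can compute a state with excess at most $R^2$, defect $O(\Gamma/\Lambda)$, and all slacks at least $2\gamma$. If its excess is positive, then $\df(\Mref)\le2\Gamma$.
\end{lemma}

\begin{theorem}[Fine Phase]\label{thm:fine}
Given the state of Lemma~\ref{lem:coarse}, we can compute, with high probability and in $\tO(n^{7/3}\log W)$ time, a state with excess at most $R\Lambda$ and defect $O(\Gamma\log n/\Lambda)$.
\end{theorem}

Since $\Lambda\ge\log^2n$, these two statements prove Theorem~\ref{thm:halve}.

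\paragraph{Size of the Numbers.}
The proofs below show that the clock advances by $O(\Gamma)$ in one call, so labels rise by $O(\Gamma)$. The label of a vertex that is free at the end of the call falls by $O(\Gamma)$. In a state, each matched edge has slack $O(\Gamma)$. This bounds the labels of matched vertices from below and the values $z$ from above. All numbers therefore stay below $\mathrm{poly}(n)\cdot W$ in magnitude.

\section{Maintaining Good Weights}\label{sec:rounds}

We now prove Theorem~\ref{thm:fine}. Let $\rho=\delta\Gamma/\Lambda$ and $\ell=Kn\tau\log^2n$, where $K$ is a constant fixed in Lemma~\ref{lem:pot}. We repeat the following round as long as the excess is larger than $R\Lambda$.

\begin{algorithm}[One round]\label{alg:round}
The input is a state $(M^0,\pi^0,z^0)$ with excess $x>R\Lambda$ and slacks $s^0\ge2\gamma$.
\begin{enumerate}
\item Let $T=\lfloor\rho/x\rfloor$. Let $H$ consist of $M^0$, all edges inside a set of $\supp z^0$, and a sample containing each edge independently with probability $1/\tau$.
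\item Let $\tc=c-d$, where the \emph{discount} $d(e)$ is $s^0(e)$ on $M^0$, is $\lceil(1-\delta)s^0(e)\rceil$ on $H\setminus M^0$, and is $0$ elsewhere.
\item An edge outside $H$ is idle if $s^0(e)>2T$. Otherwise its weight is the largest power of two not exceeding $s^0(e)$. Run the preprocessing of Theorem~\ref{thm:search}.
\item Use Lemma~\ref{lem:rebuild} to obtain a structured solution for $\tc$ with matching $M^0$. Set the clock to $0$.
\item\label{step:search} Run weighted searches on one common clock, which may not pass $T$. The roots of each search are the free nodes that are not parked.
\begin{itemize}[nosep]
\item If a search forms a large blossom, end the search. Choose a vertex $v$ of the blossom with $f(v)\ge0$, make $v$ free in place of the root, and \emph{park} the blossom.
\item If a search augments into a parked blossom, delete that blossom from the forest. Its members become nodes.
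\end{itemize}
Stop after the first search at whose end (a) the clock equals $T$, (b) the excess is at most $x/2$, or (c) the spread exceeds $12\ell/\phi$. Call the result $(\widehat M,\pi^1,z^1)$.
\item Augment $M^0$ along those components of $M^0\triangle\widehat M$ that are augmenting paths for $M^0$. Call the result $M^1$.
\item\label{step:clean} Liquidate every set that $M^1$ does not fill, round the dual, and return it together with $M^1$.
\end{enumerate}
\end{algorithm}

\subsection{Correctness of a Round}

Under the dual $(\pi^0,z^0)$ and the costs $\tc$, an edge has slack $s^0(e)-d(e)$. This is $0$ on $M^0$. Since $\delta s^0\ge2\delta\gamma\ge2$, we have
\begin{equation}\label{eq:margin}
s^0(e)-d(e)\ \ge\ \lfloor\delta s^0(e)\rfloor\ \ge\ \tfrac\delta2\,s^0(e)\ \ge\ \tfrac\delta2\,d(e)\qquad\text{for all }e\notin M^0.
\end{equation}
The tight edges are thus exactly $M^0$, and Lemma~\ref{lem:rebuild} applies. Rebuilding does not raise any label, so $f=\pi-\pi^0$ never exceeds the clock.

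An edge $uv\notin H$ lies in no set of $\supp z^0$, so $\tc(uv)-\pi^0(u)-\pi^0(v)=s^0(uv)$. The weights lie between $\gamma$ and $2T\le n^5\gamma$. The edge classes therefore meet the requirements of Section~\ref{sec:search}.

A parked blossom has value $0$ and small members, and its labels do not move while it is parked. Hence every set in $\supp z$ stays small. Parked blossoms are disjoint, so there are at most $R$ of them at a time. The free vertex of a root has been free since the round began, and its label is an integer plus the clock. By Fact~\ref{fact:search}(c), the dual is half-integral after every search.

\begin{lemma}
The vertex $v$ in Step~\ref{step:search} exists.
\end{lemma}
\begin{proof}
The blossom is connected by tight edges, and it is too large to lie in one set of $\supp z^0$. It therefore has a tight edge $uv$ that lies in no such set. Tightness gives $\pi(u)+\pi(v)\ge\tc(uv)$. Feasibility of $(\pi^0,z^0)$ gives $\tc(uv)\ge\pi^0(u)+\pi^0(v)$. So $f(u)+f(v)\ge0$.
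\end{proof}

The dual stays feasible for $\tc\le c$, and hence for $c$. The round therefore returns a state with all slacks at least $2\gamma$.

\subsection{The Augmenting Paths Have Small Total Slack}

\begin{lemma}\label{lem:round}
Let $x'$ be the excess after the round. Then $0\le x'\le x$, and:
\begin{enumerate}[(i)]
\item The round performs at most $R+1+(x-x')$ searches.
\item The defect of the state grows by at most $\frac{2\Gamma}\Lambda\cdot\frac{x-x'}x+\frac{2\rho}\Lambda$.
\item The value $\df(\Mref)$ grows by at most $\rho/\Lambda$. If the clock reaches $T$, it falls by at least $\rho/8-\rho/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M^2$ be obtained from $M^0$ by flipping the remaining components of $M^0\triangle\widehat M$. Write $F^0,F^1,F^2,\widehat F$ for the four sets of free vertices, and let $f=\pi^1-\pi^0$.

The set $P=\widehat F\setminus F^0$ consists of free vertices of parked blossoms. So $|P|\le R$, and $f\ge0$ on $P$. Every path among the remaining components has an end in $P$. Let $Q\subseteq F^0$ be the set of ends of these paths outside $P$. Then $|Q|\le|P|$, and
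\[
F^1=(F^0\cap\widehat F)\cup Q\subseteq F^0,\qquad F^2=(F^0\setminus Q)\cup P .
\]
In particular $|\widehat F|-R\le|F^1|\le|\widehat F|$. By rule (b), the excess of $\widehat M$ is more than $x/2-2$. Hence $0\le x'\le x$.

\emph{(i)} There are at most $(x-x')/2$ augmentations. A blossom stops being parked only through an augmentation, so at most $R+(x-x')/2$ blossoms are ever parked. Every search but the last ends in one of these two ways.

\emph{(ii)} For a matching $N$, let $a_i(N)\ge0$ be its defect for the costs $\tc$ and the dual $(\pi^i,z^i)$, whose objective we call $D^i$. By \eqref{eq:def},
\[
a_0(N)-a_1(N)=D^1-D^0-f(F(N)).
\]
We have $a_0(M^0)=a_1(\widehat M)=0$. Moreover, $a_1$ is affine in the indicator vector of $N$, so $a_1(M^1)+a_1(M^2)=a_1(M^0)$. Combining these identities,
\begin{align*}
a_0(M^1)+a_1(M^2)&=f(F^0)-f(F^1)\ \le\ T(x-x'),\\
a_0(M^2)+a_1(M^1)&=f(F^0)-f(F^2)=f(Q)-f(P)\ \le\ TR .
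\end{align*}
By \eqref{eq:def} and \eqref{eq:margin}, $d(M^1\setminus M^0)\le\frac2\delta a_0(M^1)$. The defect of $M^1$ for the true costs and the dual $(\pi^1,z^1)$ is therefore
\[
a_1(M^1)+d(M^1)\ \le\ TR+s^0(M^0)+\tfrac2\delta\,T(x-x').
\]
Each set $B$ that $M^1$ does not fill contributes at least $2z^1(B)$ to $a_1(M^1)$. By Fact~\ref{fact:liq}, Step~\ref{step:clean} adds at most
\[
TR/2+n(\gamma+1)\ \le\ \rho/\Lambda
\]
to the defect of any matching. Here we used $TR\le\rho R/x\le\rho/\Lambda$ and $n(\gamma+1)=O(\Gamma/n^4)$. Substituting $T\le\delta\Gamma/(\Lambda x)$ gives (ii).

\emph{(iii)} Recall that $\df(\Mref)=c(\Mref)+\pi(Z)-D$. Rebuilding does not increase it. Every search has at least $|Z|+x/2-R\ge|Z|+x/4$ roots, while $\pi(Z)$ rises at rate at most $|Z|$. So $\df(\Mref)$ falls at rate at least $x/4$. Finally $T\ge\rho/(2x)$, and Step~\ref{step:clean} adds at most $\rho/\Lambda$.
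\end{proof}

\subsection{Large Spread Increases the Slacks}

Let $s^1$ denote the slacks of $(\pi^1,z^1)$ for the true costs. Call an edge \emph{low} if $s^1(e)<(1-\delta)s^0(e)$. No edge of $H$ is low, because $s^1\ge d$.

\begin{lemma}\label{lem:sample}
With high probability there are $O(n\tau\log n)$ low edges.
\end{lemma}
\begin{proof}
Fix the input state of the round. Every dual determines a set of low edges, and we count these sets. There are $n^{O(n)}$ laminar families. For a fixed family, the slacks are fewer than $n^2$ affine functions of at most $2n$ variables. Halfspaces of this number and dimension produce $n^{O(n)}$ distinct patterns. So there are $n^{O(n)}$ possible sets, none of which depends on the sample.

A set with more than $Cn\tau\ln n$ edges avoids the sample with probability at most $n^{-Cn}$. For a large constant $C$, with high probability no such set avoids it. The actual set of low edges does avoid it.
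\end{proof}

For a state with slacks $s$, define the potential
\[
\Phi=\sum_e\ln\min\{s(e),2\Gamma\}.
\]
Between rounds all slacks are at least $2\gamma$. Each term thus ranges over an interval of length at most $5\ln n$.

\begin{lemma}\label{lem:pot}
If $K$ is large enough, then with high probability a round changes $\Phi$ by at least $\frac\phi6\spr(\pi^1)-\ell$.
\end{lemma}
\begin{proof}
Let $\Delta(e)$ be the change in the term of $e$. Step~\ref{step:clean} only increases slacks. A low edge has $\Delta(e)\ge-5\ln n$, and every other edge has $\Delta(e)\ge\ln(1-\delta)\ge-2\delta$.

Call an edge \emph{exceptional} if it is low or lies inside a set of $\supp z^1$. Those sets are small, so at most $n\tau/2$ edges are of the second kind. We claim that every edge $e=uv$ that is not exceptional satisfies
\[
\Delta(e)\ge\mu(e)/3-3\delta .
\]
This is clear if $e$ is not weighted. Otherwise $s^1(e)=s^0(e)-f(u)-f(v)$ and $s^0(e)<2w(e)$. There are two cases.
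\begin{itemize}[nosep]
\item If $f(u)+f(v)\ge0$, then this sum is at most $\delta s^0(e)$. So $\mu(e)\le2\delta$, and the claim follows.
\item If $f(u)+f(v)<0$, then $s^1(e)\ge(1+\mu(e)/2)\,s^0(e)$. The right side is at most $3T\le2\Gamma$. So $\Delta(e)\ge\ln(1+\mu(e)/2)\ge\mu(e)/3$.
\end{itemize}
Sum over all edges, using $\delta n^2=n\tau$ and Lemma~\ref{lem:sample}. The change in $\Phi$ is at least $\frac13\sum_e\mu(e)-O(n\tau\log^2n)$. Now apply Theorem~\ref{thm:search}(i).
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
\emph{Number of rounds.} Consider the first $N\le n$ rounds, and condition on the high-probability events in all of them. Assign each round to one of the rules (a), (b), (c) that ended it. Let $N_a,N_b,N_c$ be the three counts.

A round of type (b) halves the excess, so $N_b=O(\log n)$. By Lemma~\ref{lem:pot}, a round of type (c) raises $\Phi$ by at least $\ell$, and any round lowers it by at most $\ell$. The range of $\Phi$ has length $O(n^2\log n)=O(R\ell)$. Hence
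\[
N_c\le N_a+N_b+O(R),\qquad\text{and so}\qquad N\le2N_a+O(R).
\]
The value $\df(\Mref)$ starts at no more than $2\Gamma$ and stays nonnegative. Lemma~\ref{lem:round}(iii) gives $N_a\,\rho/8\le2\Gamma+N\rho/\Lambda$, that is, $N_a\le16R\Lambda+8N/\Lambda$. Therefore $N=O(R\Lambda)$. This is less than $n$, so the phase ends after $O(R\Lambda)$ rounds.

\emph{Defect.} The sum of $(x-x')/x$ over all rounds is at most the harmonic number $1+\frac12+\dots+\frac1n$. Also $N\rho=O(\Gamma)$. By Lemma~\ref{lem:round}(ii), the final defect is $O(\Gamma\log n/\Lambda)$.

\emph{Running time.} Apart from its searches, a round takes $\tO(n^2\log W)$ time. With high probability $|H|=O(n\tau+n^2/\tau)=O(n\tau)$. The last search of a round takes $\tO(n^2)$ time. Any other search ends with spread at most $12\ell/\phi=\tO(n\tau)$. It starts either with such a spread or with $\pi\le\pi^0$. By Theorem~\ref{thm:search}(ii), it takes $\tO(n\tau)$ time.

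The initial excess is at most $R^2$, so by Lemma~\ref{lem:round}(i) there are at most $N(R+1)+R^2=\tO(R^2)$ searches. The total time is $\tO(Rn^2\log W+R^2n\tau)=\tO(n^{7/3}\log W)$.
\end{proof}

\begin{thebibliography}{BBST24}\small
\bibitem[Ass24]{Ass24} S.~Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. SOSA 2024.
\bibitem[BBST24]{BBST24} A.~Bernstein, J.~Blikstad, T.~Saranurak, T.-W.~Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. FOCS 2024.
\bibitem[BLN+20]{BLN20} J.~van den Brand, Y.~T.~Lee, D.~Nanongkai, R.~Peng, T.~Saranurak, A.~Sidford, Z.~Song, D.~Wang. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS 2020.
\bibitem[CGS15]{CGS15} M.~Cygan, H.~N.~Gabow, P.~Sankowski. Algorithmic applications of Baur--Strassen's theorem: shortest cycles, diameter, and matchings. J.~ACM, 2015.
\bibitem[CKL+22]{CKL22} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
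\bibitem[Cla95]{Cla95} K.~L.~Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J.~ACM, 1995.
\bibitem[DP14]{DP14} R.~Duan, S.~Pettie. Linear-time approximation for maximum weight matching. J.~ACM, 2014.
\bibitem[DPS18]{DPS18} R.~Duan, S.~Pettie, H.-H.~Su. Scaling algorithms for weighted matching in general graphs. ACM Trans.\ Algorithms, 2018.
\bibitem[Edm65]{Edm65} J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J.~Res.\ Nat.\ Bur.\ Standards B, 1965.
\bibitem[Gab85]{Gab85} H.~N.~Gabow. A scaling algorithm for weighted matching on general graphs. FOCS 1985.
\bibitem[Gab18]{Gab18} H.~N.~Gabow. Data structures for weighted matching and extensions to $b$-matching and $f$-factors. ACM Trans.\ Algorithms, 2018.
\bibitem[GMG86]{GMG86} Z.~Galil, S.~Micali, H.~N.~Gabow. An $O(EV\log V)$ algorithm for finding a maximal weighted matching in general graphs. SIAM J.\ Comput., 1986.
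\bibitem[GT91]{GT91} H.~N.~Gabow, R.~E.~Tarjan. Faster scaling algorithms for general graph-matching problems. J.~ACM, 1991.
\bibitem[HJS26]{HJS26} B.~Haeupler, Y.~Jiang, T.~Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556.
\bibitem[HK12]{HK12} C.-C.~Huang, T.~Kavitha. Efficient algorithms for maximum weight matchings in general graphs with small edge weights. SODA 2012.
\bibitem[Li26]{Li26} J.~Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633.
\bibitem[LLZ26]{LLZ26} G.~Z.~Li, J.~Li, J.~Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591.
\bibitem[Ope26]{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, github.com/openai/math, 2026.
\bibitem[Pet12]{Pet12} S.~Pettie. A simple reduction from maximum weight matching to maximum cardinality matching. Inform.\ Process.\ Lett., 2012.
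\bibitem[SW19]{SW19} T.~Saranurak, D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{app}

\subsection{Rebuilding the Blossoms}

\begin{proof}[Proof of Lemma~\ref{lem:rebuild}]
We treat each maximal set $B\in\supp z$ separately. Give the edges inside $B$ the costs $a(uv)=c'(uv)-\pi(u)-\pi(v)$. We construct a structured solution on $B$ for these costs, with a matching $M_B$ and half-integral labels $p\le0$ that vanish on its free vertices.

\emph{Construction.} Add a set $Q$ of $|B|+3$ dummy vertices, give all edges at $Q$ cost $0$, and fix $r\in Q$. Apply Theorem~\ref{thm:GT}(a) to $(B\cup Q)\setminus\{r\}$. Add $r$ as a free vertex with a sufficiently low label, and search from it. No augmentation is possible and the graph is complete, so the search continues until $B\cup Q$ is a single blossom.

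Let $(y,\zeta)$ be the resulting dual. For every vertex $v$, there is a matching of defect $0$ that misses exactly $v$. So the least cost of a matching that misses exactly $v$ is $D(y,\zeta)-y(v)$. It follows that the labels differ by integers and that all dummies have the same label. Grow the top blossom until $y$ is integral. Each blossom has a tight cycle edge that lies only in that blossom and its ancestors, so $2\zeta$ is integral too.

We claim that a blossom $J$ with $\zeta(J)>0$ that contains a dummy $q$ contains every dummy $q'$. Suppose not, and take a tight edge $qu$ inside $J$. Every blossom containing $q'$ and $u$ contains $J$. The slack of $q'u$ is then at most that of $qu$ minus $2\zeta(J)$, which is negative. This proves the claim.

Liquidate and discard all blossoms that contain a dummy, and let $p$ be the new labels. The discarded blossoms of positive value contain the free vertex $r$, so no matched edge leaves them. Matched edges therefore stay tight, and so do the cycle edges of the remaining blossoms. The dummies still share one label. Two of them are matched to each other, so this label is $0$. Feasibility of the edges at $Q$ gives $p\le0$ on $B$, with equality at each vertex matched to a dummy. Restricting to $B$ gives the desired solution.

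\emph{Assembly.} Let $\pi'=\pi+p$, with $p=0$ outside the sets $B$. Take the union of the matchings and of the blossom forests. An edge not inside any $B$ stays feasible, since $p\le0$.

On a set $B$, the old dual corresponds to the labels $0$ together with the values $z$, and it is feasible for $a$. Call its objective $D_B$, and call the new objective $D'_B$. Then \eqref{eq:def} gives $D'_B=a(M_B)\ge D_B$. Summing over $B$ gives $D(\pi',z')\ge D(\pi,z)$. The running time is $\sum_B\tO(|B|^{5/2}\log W)=\tO(n\tau^{3/2}\log W)=\tO(n^2\log W)$.

Now suppose the tight edges form a matching $M$ that fills every set in $\supp z$. Then $a(M[B])=D_B$. The defect of $M[B]$ under the new dual is nonnegative and $p\le0$, so $a(M[B])\ge D'_B$. Hence $a(M_B)=D_B$, which means that $M_B$ has defect $0$ under the old dual. It thus uses only edges of $M$ and fills $B$, so $M_B=M[B]$. The other edges of $M$ join vertices with $p=0$. They stay tight, and we add them to $M'$.
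\end{proof}

\subsection{The Coarse Phase}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Let $\theta=2\lceil\Gamma/(n\Lambda)\rceil$. Apply Lemma~\ref{lem:rebuild} with $c'=c$ to the input dual, and let $M$ be the matching it returns. From here on we keep the blossom forest and a feasible dual, but we do not require tightness. An edge between two nodes is \emph{eligible} if it is unmatched with slack less than $\theta$, or matched with slack at least $\theta$. Repeat the following steps.
\begin{enumerate}
\item While some maximal blossom has value less than $\theta/2$, liquidate and discard it.
\item Contract the nodes, and ignore those whose matched edge is not eligible. Augment along a maximal set of disjoint augmenting paths of eligible edges, using Theorem~\ref{thm:GT}(b). Stop if the excess is now at most $R^2$.
\item Grow alternating trees from all free nodes along eligible edges, forming blossoms as usual. An inner node whose matched edge is not eligible is a leaf. Then advance the clock by $\theta/2$, changing the dual as a search does.
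\end{enumerate}
One iteration takes $O(n^2)$ time.

\emph{Feasibility.} After Step~2, every node on a chosen path has a matched edge that is not eligible. By maximality, Step~3 finds no augmenting path. So every edge from an outer node to an unreached node or to another outer node has slack at least $\theta$. Every inner blossom has value at least $\theta/2$ by Step~1. The dual therefore stays feasible.

\emph{Defect.} A blossom formed in this phase always has a value divisible by $\theta/2$, so it is discarded only at value $0$. There are at most $n/2$ other blossoms. Hence the total value liquidated in Step~1 is at most $n\theta/4$.

Consider the sum of $\max\{0,s(e)-2\theta\}$ over the matched edges and the blossom cycle edges. It starts at $0$, and an edge joins this set only with slack less than $\theta$. Among these edges, Step~3 changes the slack only of matched edges that are not eligible, and it leaves that slack below $2\theta$. Liquidating a maximal blossom affects at most one edge of the set. So the sum never exceeds $n\theta/4$, and $\df(M)=s(M)\le2n\theta$ at all times.

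\emph{Number of iterations.} Let $t$ be the clock, let $x$ be the excess, and let $f$ be the change in the labels since the input state. We have $f\le t$ everywhere. The vertices of $F(M)$ have been free since the rebuilding, when they had $f=0$. Each liquidation affects at most one of them. Hence $f(F(M))\ge|F(M)|\,t-n\theta/4$.

Under the input dual, $\Mref$ has defect at most $\Gamma$ and $M$ has nonnegative defect. Comparing the two duals by \eqref{eq:def},
\[
0\le\df(\Mref)\le\df(M)+\Gamma+f(Z)-f(F(M))\le\Gamma+3n\theta-xt .
\]
The clock advances only while $x>R^2$, so $t\le2\Gamma/R^2$. There are thus $O(\Gamma/(R^2\theta))=O(R\Lambda)$ iterations. If the final excess is positive, the same inequality gives $\df(\Mref)\le\Gamma+3n\theta$.

\emph{Clean-up.} No blossom is large at the start, and at most $R$ large blossoms grow at any time. Their total value is at most $Rt=O(\Gamma/R)$. Liquidate them and round the dual. This gives a state with all slacks at least $2\gamma$, and it adds $O(\Gamma/R)$ to both $\df(M)$ and $\df(\Mref)$. Since $n\theta=O(\Gamma/\Lambda)$, the lemma follows.
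\end{proof}

\end{document}
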